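\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}

\swapnumbers
\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{ttt}[theo]{}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rem}[theo]{Remark}
\newtheorem{rems}[theo]{Remarks}

\newcommand{\calM}{\mathscr{M}}
\newcommand{\calO}{\mathscr{O}}
\newcommand{\calQ}{\mathscr{Q}}
\newcommand{\Ab}{\mathbf{A}}
\newcommand{\Pb}{\mathbf{P}}
\newcommand{\bbF}{\mathbb{F}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbZ}{\mathbb{Z}}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\tr}{tr}
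\DeclareMathOperator{\N}{N}
\newcommand{\step}[1]{\par\smallskip\noindent\emph{#1}}

\title{Quartic surfaces violating the Hasse principle\\ are Zariski dense in the moduli space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Over an arbitrary number field, we construct non-singular quartic surfaces of geometric Picard rank one that have points over every completion, but over no extension of odd degree. They are Zariski dense in the moduli space of K3 surfaces of degree four. The obstruction is transcendental. The same method proves density for del Pezzo surfaces of degree two, the one degree for which the question remained.
\end{abstract}

\section{Introduction}

\begin{ttt}
A.-S.~Elsenhans and J.~Jahnel~\cite{EJ} proved that the cubic surfaces over a number field $K$ that violate the Hasse principle are Zariski dense in their moduli space. J.~Jahnel and D.~Schindler~\cite{JS} did the same for del Pezzo surfaces of degree four. Both results concern rational surfaces and rest on algebraic Brauer classes.

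The next surfaces in $\Pb^3$ are the quartics, which are K3 surfaces. Many special quartics are known to violate the Hasse principle, notably diagonal ones~\cite{SD,Br,Sa}. B.~Hassett and A.~V\'arilly-Alvarado~\cite{HV} found the first counterexample among K3 surfaces of geometric Picard rank one. J.~Berg and A.~V\'arilly-Alvarado~\cite{BV} found one that is obstructed by a class of order three. These are individual surfaces of degree two over~$\bbQ$.

To our knowledge, no quartic counterexample of geometric Picard rank one has been given. Nor have counterexamples been shown to be dense in any of the $19$-dimensional moduli spaces of polarized K3 surfaces, cf.~\cite[Remark~1.5]{JS}.
\end{ttt}

\begin{ttt}
\label{transc}
Algebraic classes are not expected to suffice for this. If a quartic surface $S$ has geometric Picard rank one then $H^1(K,\Pic S_{\overline K})=0$, and every algebraic Brauer class is constant. Thus, a quartic with an algebraic obstruction lies on a Noether--Lefschetz divisor. Shafarevich's conjecture predicts that finitely many such divisors contain all the quartics of higher rank over a fixed field~$K$.
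\end{ttt}

\begin{ttt}
This leads to two questions.
\begin{itemize}
\item[i)] Can a transcendental class obstruct the Hasse principle on a quartic surface of geometric Picard rank one?
\item[ii)] Does the failure of the Hasse principle over $K$ impose any algebraic condition on the moduli of a quartic surface?
\end{itemize}
\end{ttt}

\begin{ttt}
The answers are yes and no, respectively. We prove the following (Theorem~\ref{dense}).

\emph{Over every number field, the non-singular quartic surfaces of geometric Picard rank one that have points everywhere locally, but no zero-cycle of odd degree, are Zariski dense in the moduli space.}

This is the counterpart of R.~van Luijk's theorem~\cite{vL} that the quartics over $\bbQ$ of geometric Picard rank one with infinitely many rational points are dense.

In Appendix~\ref{dp2}, we apply the method to del Pezzo surfaces of degree two. Earlier counterexamples in that degree may be found in~\cite{KT,Co}. Del Pezzo surfaces of degree one or at least five satisfy the Hasse principle. Together with \cite{EJ} and~\cite{JS}, we therefore obtain density in every degree in which a counterexample exists. All results are unconditional.
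\end{ttt}

\section{A family of quartic surfaces}

\begin{ttt}
Let $\calM\cong\Ab^{40}$ be the space of symmetric $4\times4$ matrices of linear forms in $T_0,\ldots,T_3$, and $\calQ\cong\Ab^{10}$ the space of quadratic forms in these variables. To $(M,q)\in\calM\times\calQ$, we attach the surface $S\subset\Pb^3$ given by
\begin{equation}
\label{eq}
q^2=\det M .
\end{equation}
By Lemma~\ref{dominant}, the morphism $(M,q)\mapsto q^2-\det M$ to the space of all quartic forms is dominant.

We put $\varphi:=\frac12Y^tMY$, for $Y=(Y_0,\ldots,Y_3)^t$. A point $x\in\Pb^3(F)$ yields a quadratic form $\varphi_x$ over the field $F$, well defined up to a scalar. A zero of a form is called \emph{non-singular} if some partial derivative does not vanish there.
\end{ttt}

\begin{ttt}
\label{class}
Suppose that $S$ is non-singular, over a field of characteristic zero, and let $x\in S(F)$. Then $\rk M(x)\geq3$, as otherwise both sides of~(\ref{eq}) would vanish to order two at~$x$. Moreover, $\det M(x)$ is a square. Hence $\varphi_x$ is similar to
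$$\langle1,-a,-b,ab\rangle\qquad\text{or}\qquad\langle0,-a,-b,ab\rangle$$
for some $a,b\in F^*$. The quaternion class
$$\alpha(x):=(a,b)\in\Br(F)$$
is that of the even Clifford algebra of any non-degenerate ternary subform of~$\varphi_x$. It is compatible with extensions of $F$, and \emph{it vanishes if and only if $\varphi_x$ has a non-singular zero over~$F$.}

Over every local ring of $S$, the form $\varphi$ has a unimodular ternary subform. The class at the generic point is therefore unramified. It defines an element $\alpha\in\Br(S)$, whose values are the $\alpha(x)$.
\end{ttt}

\begin{defi}
Let $v$ be a finite prime of the number field $K$, with completion $K_v$, valuation ring $\calO_v$, and residue field $\bbF_v$. Let $\varepsilon\in\frac12\bbZ/\bbZ$. Consider the following conditions on a pair $(M,q)$ over $K_v$, where $S$ is allowed to be singular.
\begin{itemize}
\item[(L1)] $S$ has a non-singular $K_v$-rational point.
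\item[(L2)] For every finite extension $F/K_v$ and every $x\in S(F)$, the form $\varphi_x$ has a non-singular zero over $F$ if and only if $[F:K_v]\,\varepsilon=0$.
\end{itemize}
We call $(M,q)$ \emph{$\varepsilon$-admissible} if both conditions hold on a whole $v$-adic neighbourhood of $(M,q)$. Note that (L1) is an open condition anyway, by the implicit function theorem. For non-singular $S$, condition (L2) says that $\inv_F\alpha(x)=[F:K_v]\,\varepsilon$.
\end{defi}

\begin{ttt}
We will construct pairs over $K$ that are $\frac12$-admissible at one finite prime and $0$-admissible at all the others. The reciprocity law then excludes points of odd degree.

The difficulty lies in the primes of bad reduction, which cannot be prescribed. A general $M$ has rank two at ten points $P$, and each $\varphi_P$ defines a pair of planes. At a prime dividing $q(P)$, the reduction of $S$ passes through~$P$. If the two planes are conjugate over the residue field then nothing forces $\alpha$ to be constant. The condition $q(P)=0$ has codimension one, so a geometric sieve does not remove these primes.

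However, the ten points lie on no quadric. Thus, the ten values $q(P)$ are \emph{coordinates} on~$\calQ$. We may take them to be norms from the quadratic extensions over which the planes are defined. After this substitution, the harmful locus has codimension two.
\end{ttt}

\begin{rems}
i) The surface $S$ is the section $w=q$ of the double solid $w^2=\det M$, and $\alpha$ is the restriction of the class of M.~Artin and D.~Mumford~\cite{AM}. Lemma~\ref{dominant} is analogous to A.~Beauville's theorem~\cite{Be2} on anticanonical sections of smooth Fano threefolds.

ii) Clifford algebras of quadric bundles were used on K3 surfaces of degree two in~\cite{HVV,HV,MSTV}. The problem of making such a class constant at all primes is discussed in~\cite[Section~5.5]{MSTV}. Replacing linear forms by norms is a device from the descent theory of conic bundles~\cite{CTS}.
\end{rems}

\section{Primes with invariant zero}

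\begin{lem}
\label{hensel}
Let $v$ be a finite prime, and let $\varphi$ and $q$ have coefficients in $\calO_v$. Assume {\rm(L1)}. Assume further that, for every finite extension $\kappa/\bbF_v$ and every $\kappa$-rational point $\overline x$ of the reduction of $S$, the form $\varphi_{\overline x}$ has a non-singular zero over~$\kappa$. Then $(M,q)$ is $0$-admissible.
\end{lem}

\begin{proof}
Write $x\in S(F)$ in primitive integral coordinates. Hensel's lemma lifts a non-singular zero of $\varphi_{\overline x}$ to one of $\varphi_x$. The second assumption depends only on the reductions of $\varphi$ and $q$, so the argument applies to all nearby pairs.
\end{proof}

\begin{prop}[Arbitrary primes]
\label{zero}
Let $M_*$ be the matrix belonging to
$$\varphi=T_0Y_0Y_2+T_1Y_0Y_3+T_2Y_1Y_2+T_3Y_1Y_3 .$$
Then $(M_*,T_0^2)$ is $0$-admissible at every finite prime.
\end{prop}

\begin{proof}
The surface is $T_0^4=(T_0T_3-T_1T_2)^2$, and $(1\!:\!0\!:\!0\!:\!1)$ is a non-singular point over~$K_v$. For any $\overline x\in\Pb^3(\kappa)$, some monomial $Y_iY_j$ occurs in $\varphi_{\overline x}$ with a non-zero coefficient. The $i$-th unit vector is then a non-singular zero, also in characteristic two. Apply Lemma~\ref{hensel}.
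\end{proof}

\begin{ttt}
For a quartic form $f$ in $T_0,\ldots,T_3$, let $D_i(f)$ be the discriminant of the ternary quartic $f|_{T_i=0}$. It is an integral polynomial in the coefficients, and it is non-zero exactly when this plane curve is non-singular.
\end{ttt}

\begin{prop}[Large primes]
\label{large}
Let $v$ be an odd prime with $\#\bbF_v\geq37$, and let $M$ and $q$ have coefficients in $\calO_v$.
\begin{itemize}
\item[\rm a)] Suppose that $D_i(q^2-\det M)$ is a unit for some~$i$. Suppose also that, at every point $\overline x$ of the reduction of $S$, over a finite field $\kappa$, for which $\rk M(\overline x)\leq2$, the form $\varphi_{\overline x}$ is a product of two non-proportional linear forms over~$\kappa$. Then $(M,q)$ is $0$-admissible.
\item[\rm b)] If $D_i(\det M)$ is a unit then $(M,T_i^2)$ is $0$-admissible.
\end{itemize}
\end{prop}

\begin{proof}
a) The plane $T_i=0$ meets the reduction of $S$ in a non-singular curve of genus three. Since $\ell+1>6\sqrt\ell$ for $\ell\geq37$, Weil's bound provides an $\bbF_v$-rational point on it. This point is non-singular on the surface, whence (L1). A quadratic form of rank at least three over $\kappa$ has a non-singular zero, and so does a product of two non-proportional linear forms. Thus, Lemma~\ref{hensel} applies.

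b) One has $D_i(T_i^4-\det M)=\pm D_i(\det M)$. A point of the reduction of $S$ with $\rk M(\overline x)\leq2$ would lie on $T_i=0$ and be a singular point of the curve $T_i=\det M=0$. So there is no such point, and a) applies.
\end{proof}

\begin{rem}[The real primes]
\label{real}
Let $\Omega_\bbR\subset\calM(\bbR)$ be the set of all $M$ such that $\varphi_x$ takes both signs for every $x\in\Pb^3(\bbR)$, and $\det M$ is positive somewhere. This is a cone. It is open, as $\Pb^3(\bbR)$ is compact, and it contains~$M_*$. For $M\in\Omega_\bbR$, we note three facts.

i) If $S$ is non-singular then $\alpha$ vanishes at all its real points.

ii) At a real point where $M$ has rank two, both planes are real.

iii) Let $q_\infty$ be a real quadratic form having a non-singular real zero at which $\det M>0$. Suppose that $q_t/t^2\to q_\infty$ for $t\to\infty$. Then the surface $q_t^2=\det M$ has a real point for all large~$t$. Indeed, $q_t$ has a zero close to the given one, and $q_t^2-\det M$ is negative there. At a fixed point with $q_\infty\neq0$, it is eventually positive.
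\end{rem}

\section{The distinguished prime--A ramified twist}

\begin{ttt}
To obtain the invariant $\frac12$, we start with a surface that is stable under $(T_2,T_3)\mapsto(-T_2,-T_3)$ and twist it by a ramified quadratic extension. Points of odd degree then reduce to fixed points of the involution, where $\varphi$ is easy to control.
\end{ttt}

\begin{prop}
\label{half}
Let $v$ be a finite prime of residue characteristic at least $7$ such that $\#\bbF_v\equiv1\pmod4$. Then there is some $M\in\calM(K_v)$ for which $(M,T_0^2)$ is $\frac12$-admissible.
\end{prop}

\begin{proof}
\emph{First step.} The construction.

Let $\pi$ be a uniformizer and $a\in\calO_v^*$ a non-square. Since $-1$ is a square, $-a$ is a non-square as well. Put
\begin{gather*}
A:=\begin{pmatrix}T_0+T_1&0\\0&-a(T_0-T_1)\end{pmatrix},\qquad
B:=\begin{pmatrix}T_2&-2T_3\\aT_3&2T_2\end{pmatrix},\\
C:=\begin{pmatrix}T_0+\frac34T_1&0\\0&-\frac1a(T_0-\frac34T_1)\end{pmatrix},\qquad
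M^0:=\begin{pmatrix}A&B\\B^t&C\end{pmatrix}.
\end{gather*}
We will show that the pair
\begin{equation}
\label{model}
\left(\begin{pmatrix}A&\pi B\\\pi B^t&\pi C\end{pmatrix},\ \pi T_0^2\right)
\end{equation}
is $\frac12$-admissible. This is enough. For $g:=\diag(\pi^{-1},1,1,1)$, the substitution $(M,q)\mapsto(gMg,q/\pi)$ changes neither $S$ nor the isometry classes of the forms~$\varphi_x$.

One has
\begin{equation}
\label{roots}
T_0^4-\det A\det C=\tfrac1{16}\,T_1^2\,(25T_0^2-9T_1^2).
\end{equation}
As $(3\!:\!5)$ is a simple root, $(3\!:\!5\!:\!0\!:\!0)$ is a non-singular point of the surface. This gives (L1).

\step{Second step.} Two properties of the reduction of $M^0$.

At the roots $(1,0)$ and $(3,\pm5)$ of~(\ref{roots}), the pair $(-\det A,-\det C)$ takes the values $(a,\frac1a)$ and $(-16a,-\frac{81}{16a})$. Thus:
\begin{itemize}
\item[(I)] At every root of~(\ref{roots}) in a field $\kappa\supseteq\bbF_v$, both $-\det A$ and $-\det C$ lie in $a\kappa^{*2}$.
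\end{itemize}
The other property is this.
\begin{itemize}
\item[(II)] At every point $\overline x$ of $T_0^4=\det M^0$ over $\overline\bbF_v$ with $(\overline x_0,\overline x_1)\neq(0,0)$, the rank of $M^0$ is at least three.
\end{itemize}
For $\overline x_0\neq0$, the rank is four. Otherwise, we may take $(\overline x_0,\overline x_1)=(0,1)$. Then $A=\diag(1,a)$ and, for $n:=\overline x_2^2+a\overline x_3^2$,
$$C-B^tA^{-1}B=\diag\big(\tfrac34-n,\ \tfrac1a(\tfrac34-4n)\big).$$
This matrix is non-zero, which proves~(II).

\step{Third step.} Condition (L2).

Let $(M,q)$ be any pair whose coefficients are congruent to those of~(\ref{model}) modulo~$\pi^3$. Choose $\rho=\sqrt\pi\in\overline{K_v}$, and put $E:=\diag(1,1,\rho,\rho)$ and $T':=(T_0,T_1,\rho T_2,\rho T_3)$. Then
$$M(T)=E\,M^1(T')\,E\qquad\text{and}\qquad q(T)=\pi\,q^1(T'),$$
where $M^1\equiv M^0$ and $q^1\equiv T_0^2$ modulo $\rho$, coefficientwise. The surface $S$ is given by $q^1(T')^2=\det M^1(T')$.

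Let $F/K_v$ be finite, with residue field $\kappa$, and let $x\in S(F)$. Write $x':=(x_0,x_1,\rho x_2,\rho x_3)$ and
$$\mu:=\max(|x_0|,|x_1|),\qquad\nu:=\max(|\rho x_2|,|\rho x_3|).$$

\step{First case.} $\mu>\nu$.

Scale $x$ so that $\mu=1$. Then $x'$ reduces to $(\overline x_0,\overline x_1,0,0)$, and $(\overline x_0,\overline x_1)\in\kappa^2$ is a root of~(\ref{roots}). The matrix $M(x)$ has blocks $A'$, $B'$, and $\pi C'$ over $F$, where $A'$ and $C'$ reduce to $A(\overline x)$ and $C(\overline x)$, and the entries of $B'$ have absolute value less than~$|\rho|$. Completing the square transforms $M(x)$ into $\diag(A',\pi C'')$, where $C''=C'-\pi^{-1}B'^tA'^{-1}B'$ has the same reduction as~$C'$.

A unimodular binary form over $\calO_F$ is determined by the square class of its determinant. By~(I), we find
$$\varphi_x\cong\langle1,-a,-\pi,a\pi\rangle .$$
This is the norm form of the quaternion division algebra over $K_v$. It is isotropic over $F$ if and only if $[F:K_v]$ is even.

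\step{Second case.} $\mu<\nu$.

Scale $x$ so that $\max(|x_2|,|x_3|)=1$. Then $x'/\rho$ reduces to $(0,0,\overline x_2,\overline x_3)$, and the equation of $S$ gives $0=\det B(\overline x)=2(\overline x_2^2+a\overline x_3^2)$. Hence $[\kappa:\bbF_v]$ is even.

As $B(\overline x)\neq0$, there are $i\leq1$ and $j\geq2$ such that the entries of $M^1(x')$ satisfy $|m_{ii}m_{jj}|<|m_{ij}|^2$. Since $E$ is diagonal, the same inequality holds for the entries of $M(x)$. For these, $m_{ij}^2-m_{ii}m_{jj}$ is a non-zero square in~$F$. So $\varphi_x$ contains a hyperbolic plane and has a non-singular zero.

\step{Third case.} $\mu=\nu$.

There is some $\rho'\in F$ with $|\rho'|=|\rho|$. Hence the ramification index of $F/K_v$ is even. Scale $x$ so that $\mu=1$, and put $E':=\diag(1,1,\rho',\rho')$. The matrix $E'^{-1}M(x)E'^{-1}$ has entries in $\calO_F$, and its reduction has the same rank as that of $M^1(x')$. By~(II), this rank is at least three. Hensel's lemma shows that $\varphi_x$ has a non-singular zero.

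In each case, (L2) holds for $\varepsilon=\frac12$.
\end{proof}

\section{The main result}

\begin{ttt}
\label{thin}
A subset of $K^n$ is \emph{thin}~\cite[Section~9.1]{Se} if it is contained in the union of a proper closed subset and the images of finitely many sets $W(K)$. Here, each $W$ is geometrically irreducible and $W\to\Ab^n$ is dominant and generically finite of degree at least two. We use two standard properties.

i) The preimage of a thin set under a dominant morphism $\Ab^m\to\Ab^n$ with geometrically irreducible generic fiber is thin. Indeed, over the generic point, each cover stays geometrically irreducible after pull-back.

ii) If $\Theta\subset K^m\times K^n$ is thin then, for $x$ outside a thin subset of $K^m$, the slice $\Theta_x\subset K^n$ is thin. Indeed, either the general fiber of $W\to\Ab^m$ is geometrically irreducible, or this map factors, on a dense open subset, through a cover of $\Ab^m$ of degree at least two.
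\end{ttt}

\begin{theo}
\label{main}
Let $K$ be a number field and $\Theta\subset(\calM\times\calQ)(K)$ a thin set. Then there is a pair $(M,q)$ over $K$, not in $\Theta$, with the following properties. The surface $S\colon q^2=\det M$ is non-singular and has points over all completions of~$K$, but every closed point of $S$ has even degree. This failure of the Hasse principle is a Brauer--Manin obstruction, caused by~$\alpha$.
\end{theo}

\begin{proof}
By Lemma~\ref{dominant}, the pairs for which $S$ is singular form a proper closed subset. We add it to~$\Theta$. Fix a prime $v_0$ as in Proposition~\ref{half}. Put $\varepsilon_{v_0}:=\frac12$, and $\varepsilon_v:=0$ for all other primes.

\step{First step.} The choice of $M$.

For a finite prime $v$, let $\Omega_v$ be the set of all $M\in\calM(K_v)$ such that $(M,T_i^2)$ is $\varepsilon_v$-admissible for some~$i$. It is open, and non-empty by Propositions~\ref{zero} and~\ref{half}. Put $\Omega_v:=\Omega_\bbR$ for real $v$, and impose no condition for complex~$v$.

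The four polynomials $D_i(\det M)$ on $\calM$ are non-zero, by Lemma~\ref{nodes}. The $i$-th one does not involve the coefficients of~$T_i$. By Lemma~\ref{codim}, their common zero locus has codimension at least two. For almost all $v$, Proposition~\ref{large}.b) shows that $\Omega_v$ contains every integral $M$ whose reduction avoids this locus.

Thus, Lemma~\ref{sieve} applies. As the archimedean $\Omega_v$ are open cones, it yields some $M\in\calM(K)$ that lies in $\Omega_v$ for \emph{every} prime~$v$. Since the lemma lets us avoid a thin set, we may require that $M$ lies in the open set $\calM^\circ$ of Lemma~\ref{nodes} and, by~\ref{thin}.ii), that $\Theta_M\subset\calQ(K)$ is thin. From now on, $M$ is fixed.

\step{Second step.} The substitution of norms.

Let $Z=\Spec L\subset\Pb^3_K$ be the reduced scheme formed by the ten points where $M$ has rank two. Let $Z'=\Spec L'$ be its \'etale double cover that parametrizes the two planes of $\varphi_x=0$, for $x\in Z$. Choose homogeneous coordinates $P\in L^4$ for~$Z$. By Lemma~\ref{nodes}, the linear map
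$$\calQ(K)\longrightarrow L,\qquad q\mapsto q(P),$$
is bijective. Regard $L'$ as an affine space $\Ab^{20}$ over $K$, and define a morphism $\Ab^{20}\to\calQ$, $u\mapsto q_u$, by
$$q_u(P)=\N_{L'/L}(u).$$
Over $\overline K$, there are linear coordinates $u_j,u_j'$ on $\Ab^{20}$, corresponding to the two planes at the $j$-th point, in which this morphism reads
$$(u_j,u'_j)_{1\leq j\leq10}\ \mapsto\ (u_ju'_j)_{1\leq j\leq10}.$$
In particular, it is flat, and its generic fiber is geometrically irreducible. Observe that $q_u=T_i^2$ for $u=T_i(P)\in L$.

We define two closed subsets of $\Ab^{20}_K$,
\begin{align*}
V_1&:=\{u\mid D_i(q_u^2-\det M)=0\text{ for }i=0,\ldots,3\},\\
V_2&:=\{u\mid u_j=u'_j=0\text{ for some }j\}.
\end{align*}
Clearly, $V_2$ has codimension two. The polynomials $D_i(q^2-\det M)$ on $\calQ$ do not vanish at $q=0$, and the $i$-th one does not involve the coefficients of the monomials $T_iT_k$. By Lemma~\ref{codim} and flatness, $V_1$ has codimension at least two.

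\step{Third step.} The local conditions on $u$.

For finite $v$, let $\Omega'_v$ be the open set of all $u\in L'\otimes_KK_v$ such that $(M,q_u)$ is $\varepsilon_v$-admissible. It contains some $T_i(P)$, because $M\in\Omega_v$.

We claim that, for almost all $v$, it contains every integral $u$ whose reduction avoids $V_1\cup V_2$. After discarding finitely many primes, we may assume that $v\neq v_0$ is odd, that $\#\bbF_v\geq37$, and that the whole situation of the second step extends over~$\calO_v$. That is, $Z$ and $Z'$ have finite \'etale models, the reduction of $M$ has rank two on the reduction of $Z$ and rank at least three elsewhere, and the reduction of $Z'$ parametrizes the planes. Further, $P$ is primitive and $u\mapsto q_u$ has integral coefficients.

We check the assumptions of Proposition~\ref{large}.a). The first holds since $\overline u\notin V_1$. Let $\overline x$ be a $\kappa$-rational point of the reduction of $S$ with $\rk M(\overline x)\leq2$. It is one of the ten points, say the $j$-th. Equation~(\ref{eq}) gives $q_u(\overline x)=0$, that is, $\overline u_j\overline u'_j=0$. As $\overline u\notin V_2$, exactly one of the two factors vanishes. Since $\overline u$ is defined over $\bbF_v$, the group $\Gal(\overline\kappa/\kappa)$ cannot interchange the two planes at~$\overline x$. Thus, both are defined over $\kappa$, and the claim follows.

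For real $v$, let $\Omega'_v$ be the open set of all $u$ such that $q_u$ has a non-singular real zero at which $\det M>0$. By Remark~\ref{real}.ii), the norm map $L'\otimes_KK_v\to L\otimes_KK_v$ is surjective. Hence every real quadratic form is some $q_u$, and $\Omega'_v\neq\emptyset$. For complex $v$, we impose no condition.

\step{Fourth step.} The choice of $q$.

By~\ref{thin}.i), the set of $u\in L'$ with $q_u\in\Theta_M$ is thin. Lemma~\ref{sieve} provides elements $u=u_0+te$ outside this set that lie in $\Omega'_v$ for all finite $v$, with $t$ arbitrarily large and $e\in\Omega'_v$ for all real~$v$. One has $q_u/t^2\to q_e$. Put $q:=q_u$, for a sufficiently large~$t$.

Then $(M,q)\notin\Theta$, so $S$ is non-singular. It has points at the real primes by Remark~\ref{real}.iii), and at the finite primes by~(L1).

\step{Fifth step.} The non-existence of points of odd degree.

Let $F/K$ be a finite extension and $x\in S(F)$. For every prime $w$ of $F$, lying above $v$, we have $\inv_w\alpha(x)=[F_w:K_v]\,\varepsilon_v$. This is (L2) for finite $v$ and Remark~\ref{real}.i) for real~$v$. The reciprocity law for $\alpha(x)\in\Br(F)$ yields
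$$0=\sum_w\inv_w\alpha(x)=[F:K]\sum_v\varepsilon_v=\tfrac12[F:K]\qquad\text{in }\bbQ/\bbZ .$$
Hence $[F:K]$ is even.
\end{proof}

The next lemma is a form of strong approximation away from codimension two, cf.~\cite{Ek,CX}. We prove the version that was used above.

\begin{lem}
\label{sieve}
Let $V\subset\Ab^n_K$ be closed of codimension at least two, and let $\Theta\subset K^n$ be thin. For every prime $v$, finite or not, let $\Omega_v\subset K_v^n$ be open and non-empty. Assume that, for almost all $v$, the set $\Omega_v$ contains every point of $\calO_v^n$ whose reduction is not on~$V$.

Then there are $x_0,e\in K^n$ such that $e\in\Omega_v$ for all archimedean $v$ and, for infinitely many positive integers $t$, the point $x_0+te$ lies outside $\Theta$ and in $\Omega_v$ for all finite~$v$.
\end{lem}

\begin{proof}
By Bertini's irreducibility theorem, there is a dense open set of lines in $\Ab^n$ that meet $\Theta$ only in thin subsets. Call these lines good. By weak approximation, choose $e\neq0$ in all the archimedean $\Omega_v$, such that the general line of direction $e$ is good and the point at infinity of $e$ is not in the projective closure of~$V$. Take linear coordinates $(y,s)\in\Ab^{n-1}\times\Ab^1$ with $e=(0,1)$. This affects integrality at only finitely many primes.

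The projection $V\to\Ab^{n-1}$ is finite and not dominant. Hence the ideal of $V$ contains a polynomial $h(y,s)$ that is monic in $s$, and a non-zero polynomial $g(y)$. Multiplying $g$ by a further factor, we arrange that the line over $y$ is good whenever $g(y)\neq0$. For almost all $v$, every integral point at which $g$ or $h$ is a unit lies in~$\Omega_v$.

If $\#\bbF_v>\deg_sh$ then, for every integral $y$, some integral $s$ makes $h(y,s)$ a unit. So the projection of $\Omega_v$ to $K_v^{n-1}$, which is open and non-empty, contains $\calO_v^{n-1}$ for almost all~$v$. By strong approximation, some $y\in K^{n-1}$ lies in these projections for all finite~$v$. Shrinking one of them beforehand, we achieve $g(y)\neq0$.

For finite $v$, the sets $\{s\in K_v\mid(y,s)\in\Omega_v\}$ are now open and non-empty, and almost all of them contain~$\calO_v$. By strong approximation, they have a common element $s_0\in K$. They then all contain $s_0+N\bbZ$, for some integer $N>0$. Put $x_0:=(y,s_0)$. As the line is good, Hilbert's irreducibility theorem gives infinitely many positive $t\in N\bbZ$ with $x_0+te\notin\Theta$.
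\end{proof}

\begin{lem}
\label{codim}
Let finitely many non-zero polynomials on $\Ab^n$ be given, such that each variable is absent from at least one of them. Then their common zero locus has codimension at least two.
\end{lem}

\begin{proof}
A common factor cannot involve any of the variables.
\end{proof}

\begin{theo}
\label{dense}
Let $K$ be any number field, and $U\subset\Pb^{34}_K$ the space of non-singular quartic surfaces. Consider the surfaces $S\in U(K)$ such that
\begin{itemize}
\item[\rm i)] $\Pic S_{\overline K}\cong\bbZ$,
\item[\rm ii)] $S(K_v)\neq\emptyset$ for every prime $v$ of $K$,
\item[\rm iii)] $S(F)=\emptyset$ for every extension $F/K$ of odd degree, owing to a transcendental Brauer class of order two.
\end{itemize}
They are Zariski dense in $U$. Consequently, they are Zariski dense in the moduli space of polarized K3 surfaces of degree four.
\end{theo}

\begin{proof}
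Let $V\subsetneq\Pb^{34}_K$ be closed. By Lemma~\ref{dominant}, the pairs $(M,q)$ whose surface lies in $V$ are contained in a proper closed subset of $\calM\times\calQ$. Let $\Theta$ be the union of its $K$-rational points and the thin set of Lemma~\ref{picard}. Theorem~\ref{main} gives a surface outside $V$ that satisfies i), ii), and~iii). Here, $\alpha$ is non-constant, as it obstructs the Hasse principle, and therefore transcendental by~\ref{transc}. Finally, $U$ dominates the moduli space.
\end{proof}

\begin{lem}
\label{picard}
The pairs $(M,q)$ over $K$ for which $S$ is non-singular of geometric Picard rank at least two form a thin set.
\end{lem}

\begin{proof}
The argument is that of T.~Terasoma~\cite{Te}. Let $B\subset\calM\times\calQ$ be the preimage of $U$, and $G$ the image of $\pi_1(B)$ acting on the primitive part of $H^2(\,\cdot\,,\bbQ_\ell(1))$ of a geometric fiber. The geometric monodromy group over $U$ is Zariski dense in the orthogonal group~\cite{Be1}. As $B\to U$ is dominant, the one over $B$ has finite index in it. Hence no open subgroup of $G$ fixes a non-zero primitive class.

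For $b\in B(K)$ outside a thin set, the image of $\Gal(\overline K/K)$ on the cohomology of the fiber over $b$ is the whole $\ell$-adic Lie group $G$~\cite[Section~10.6]{Se}. Every divisor class on the geometric fiber is fixed by an open subgroup of $\Gal(\overline K/K)$. Its primitive part therefore vanishes, and the Picard rank is one.
\end{proof}

\begin{rem}[Limits of the method]
The proof needs the points of rank two to impose independent conditions on the linear system in which $S$ moves. We have not obtained density for K3 surfaces of other degrees, or for surfaces of degree at least five in~$\Pb^3$. Nor do the results bear on the conjectures that the Brauer--Manin obstruction is the only one for del Pezzo or K3 surfaces.
\end{rem}

\appendix
\section{Del Pezzo surfaces of degree two}
\label{dp2}

\begin{ttt}
Fix a totally positive non-square $a\in K^*$. For quadratic forms $f,g,q$ in $T_0,T_1,T_2$, consider the surface $S\subset\Pb(1,1,1,2)$ given by
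\begin{equation}
\label{eqdp}
W^2=fg+aq^2 .
\end{equation}
The map $(f,g,q)\mapsto fg+aq^2$ is dominant. Indeed, the image of its differential at $(T_0^2,T_1^2,T_2^2)$ contains every quartic monomial.

For $x\in S(F)$, put $\alpha(x):=0$ if $a$ is a square in~$F$. Otherwise, put $\alpha(x):=(a,f(x))$ or $(a,g(x))$, whichever is defined. When both are defined they agree, by~(\ref{eqdp}). If neither is, then $f$, $g$, and $q$ vanish at $x$, and $S$ is singular.

Let $v$ be a finite prime. We call a triple over $K_v$ \emph{$\varepsilon$-admissible} if all nearby triples satisfy (L1) and the following condition.
\begin{itemize}
\item[(L2$'$)] For every finite extension $F/K_v$ not containing $\sqrt a$ and every $x\in S(F)$, the class $\alpha(x)$ is defined and has invariant $[F:K_v]\,\varepsilon$.
\end{itemize}
In this appendix, $D_i$ denotes the discriminant of the binary quartic obtained by putting $T_i=0$, for $i=0,1,2$.
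\end{ttt}

\begin{lem}
\label{dplocal}
Let $v$ be a finite prime.
\begin{itemize}
\item[\rm a)] For $\lambda\in K_v^*$, the triple $(\lambda(T_1^2-aT_2^2),\,\lambda^{-1}T_1^2,\,T_0^2)$ is $\varepsilon$-admissible, where $\varepsilon=\inv_v(a,\lambda)$.
\item[\rm b)] Let $v$ be odd, $a$ a unit, and $f,g,q$ integral. Suppose that some $D_i(fg+aq^2)$ is a unit, and that $f,g,q$ have no common zero over any finite extension of $\bbF_v$ in which $a$ is a non-square. Then $(f,g,q)$ is $0$-admissible. In particular, this holds for $q=T_i^2$ if $D_i(fg)$ is a unit.
\end{itemize}
\end{lem}

\begin{proof}
a) The point $T=(0,1,0)$, $W=1$ is non-singular. Let $F/K_v$ be finite with $\sqrt a\notin F$. Every $z\in F$ with $|z-1|<|4|$ is a square. Therefore,
\begin{equation}
\label{aniso}
|s^2-at^2|\geq|4|\max(|s^2|,|at^2|)\qquad\text{for all }s,t\in F.
\end{equation}
Let $(f,g,q)$ be the given triple, and let the coefficients of $(f',g',q')$ differ from its coefficients by at most $\delta<1$. Let $x$ be an $F$-rational point of the perturbed surface, scaled so that $\max|x_i|=1$. Put $m:=\max(|x_1|,|x_2|)$. The positive constants $c_i$ below depend only on $v$, $a$, and~$\lambda$.

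If $m<1$ then $|q'(x)|=1$, and~(\ref{aniso}) gives $|4a|\leq|f'(x)g'(x)|\leq c_1\max(m^2,\delta)^2$. For small $\delta$, we thus have $m\geq c_2$ in any case. By~(\ref{aniso}) again, $|f(x)|\geq c_3$. If $\delta<|4|c_3$ then $f'(x)/f(x)$ is a non-zero square. Hence $\alpha(x)=(a,f(x))=(a,\lambda)$.

b) The section $T_i=0$ of the reduction is a non-singular curve of genus one. It has an $\bbF_v$-rational point, whence~(L1). If $\sqrt a\notin F$ then $a$ is a non-square in the residue field of~$F$. For a primitive point $x\in S(F)$, the values $f(x)$ and $g(x)$ cannot both be non-units, as~(\ref{eqdp}) would then make $q(x)$ a non-unit, too. So $\alpha(x)$ is the symbol of two units and vanishes. The assumptions depend only on the reduction. For the last assertion, a common zero of $f$, $g$, and $T_i$ would be a multiple root of $fg|_{T_i=0}$.
\end{proof}

\begin{theo}
Over every number field $K$, the del Pezzo surfaces of degree two that have points everywhere locally, but no closed point of odd degree, are Zariski dense in the moduli space.
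\end{theo}

\begin{proof}
Let $\Theta$ be a proper closed set of triples that contains those for which $S$ is singular. By dominance, it suffices to find such a surface~(\ref{eqdp}) with $(f,g,q)\notin\Theta$. Choose a finite prime $v_0$ at which $a$ is a non-square. Put $\varepsilon_{v_0}:=\frac12$, and $\varepsilon_v:=0$ otherwise.

\step{First step.} The choice of $f$ and $g$.

For finite $v$, let $\Omega_v$ be the open set of pairs $(f,g)$ such that some $(f,g,T_i^2)$ is $\varepsilon_v$-admissible. It is non-empty by Lemma~\ref{dplocal}.a). The common zero locus of the $D_i(fg)$ has codimension at least two, by Lemma~\ref{codim}. Lemmas~\ref{dplocal}.b) and~\ref{sieve} yield a pair over $K$ lying in all these~$\Omega_v$. We may assume that all $D_i(fg)$ are non-zero, that $Z:=\{f=g=0\}$ consists of four distinct geometric points, and that the slice of $\Theta$ over $(f,g)$ is a proper closed set.

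\step{Second step.} The choice of $q$.

Write $Z=\Spec L$, with homogeneous coordinates $P\in L^3$, and put $L':=L\otimes_KK(\sqrt a)$. The map $q\mapsto q(P)\in L$ has kernel $\langle f,g\rangle$ and is therefore surjective. Choose a linear section $\sigma$, and substitute
$$q=\sigma(\N_{L'/L}(u))+r_1f+r_2g,\qquad(u,r_1,r_2)\in L'\times K^2 .$$
This is a flat morphism $\Ab^{10}\to\Ab^6$, and each $T_i^2$ is the image of a $K$-rational point. So, for every finite $v$, the open set $\Omega'_v$ of parameters giving an $\varepsilon_v$-admissible triple is non-empty.

Let $V_1\subset\Ab^{10}$ be the common zero locus of the $D_i(fg+aq^2)$. Let $V_2$ be the locus where $u$ vanishes at both points of $\Spec L'$ above some geometric point of~$Z$. As in the proof of Theorem~\ref{main}, both have codimension at least two. For almost all $v$, integral parameters whose reduction avoids $V_1\cup V_2$ lie in~$\Omega'_v$. Indeed, above a common zero of $f,g,q$ over a finite field $\kappa$, the function $\overline u$ vanishes at exactly one of the two points. Thus $\sqrt a\in\kappa$, and Lemma~\ref{dplocal}.b) applies.

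At the archimedean primes, let $\Omega'_v$ be defined by $\N_{L'/L}(u)\neq0$. Lemma~\ref{sieve} gives triples outside $\Theta$ that are $\varepsilon_v$-admissible at all finite $v$, and for which $q/t^2$ tends to a non-zero form. As $a$ is totally positive, $fg+aq^2$ takes a positive value at every real prime once $t$ is large. Then $S$ has points everywhere locally.

\step{Third step.} Reciprocity.

Let $x\in S(F)$ for a finite extension $F/K$, and let $w$ be a prime of $F$ above~$v$. Then $\inv_w\alpha(x)=[F_w:K_v]\,\varepsilon_v$. This is (L2$'$) if $\sqrt a\notin F_w$, and otherwise both sides vanish. Summing over $w$ shows that $[F:K]$ is even.
\end{proof}

\section{Two geometric lemmas}

\begin{ttt}
\label{hessian}
We work over an algebraically closed field of characteristic zero. Both lemmas are checked on a classical example, the Hessian of a cubic surface in pentahedral form. Put $T_4:=-(T_0+\cdots+T_3)$ and $Y_4:=-(Y_0+\cdots+Y_3)$, and let $H\in\calM$ belong to
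$$\varphi=\tfrac12(T_0Y_0^2+\cdots+T_4Y_4^2).$$
Suppose that exactly $r$ of the five $T_i$ are non-zero at $x\in\Pb^3$, so that $r\geq2$. Any four of the $Y_i$ are linearly independent, hence $\rk H(x)=r$ for $r\leq4$. For $r=5$, we are restricting a non-degenerate form in five variables to a hyperplane, and the rank is at least three. Thus, $\rk H(x)\leq2$ exactly at the ten points $P_{ij}=e_i-e_j$, for $0\leq i<j\leq4$.

\emph{These points lie on no quadric.} Indeed, each line $T_l=T_m=0$ contains three of them, and each plane $T_m=0$ contains four of these lines. A quadric through the ten points would therefore contain five planes.
\end{ttt}

\begin{lem}
\label{nodes}
There is a dense open subset $\calM^\circ\subset\calM$ such that every $M\in\calM^\circ$ has the following properties. All $D_i(\det M)$ are non-zero. There are exactly ten points of $\Pb^3$ at which $\rk M\leq2$. The rank at these points is two, and they lie on no quadric.
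\end{lem}

\begin{proof}
In the $\Pb^9$ of symmetric matrices, the locus $\Sigma$ of rank at most two is the singular locus of the determinant. It is the image of $\Pb^3\times\Pb^3$ under the product of two linear forms, a map of degree two. So it has codimension three and degree $\frac12\binom63=10$. It is non-singular away from the locus of rank one, which has codimension six.

By Bertini's theorem, a general plane section of the determinant is non-singular, whence the first assertion. Further, the injective $M\colon\Pb^3\to\Pb^9$ that meet $\Sigma$ transversally in ten points of rank two form a dense open set. Over this set, the ten points form a finite \'etale family, and lying on no quadric is an open condition. By~\ref{hessian} and B\'ezout's theorem, $H$ belongs to this set and satisfies the condition.
\end{proof}

\begin{lem}
\label{dominant}
The morphism $(M,q)\mapsto q^2-\det M$ from $\calM\times\calQ$ to the space of quartic forms is dominant.
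\end{lem}

\begin{proof}
Let $R$ be the polynomial ring in $T_0,\ldots,T_3$, and choose $q\in R_2$ vanishing at none of the $P_{ij}$. We show that the differential at $(H,q)$,
$$(M',q')\mapsto2qq'-\tr(\adj(H)M'),$$
is surjective. By the Cauchy--Binet formula,
$$\adj H=\sum_{i<j<k}T_iT_jT_k\;w_{ijk}w_{ijk}^t ,$$
where the vector $w_{ijk}$ spans the common kernel of $Y_i$, $Y_j$, and~$Y_k$. These ten vectors represent the points $e_l-e_m$ of the $Y$-space, which lie on no quadric. So the matrices $w_{ijk}w_{ijk}^t$ are linearly independent, and the entries of $\adj H$ generate the ideal $I:=(T_iT_jT_k\mid i<j<k)$. The image of the differential is $qR_2+I_4$.

The space $(R/I)_4$ is spanned by monomials in at most two of the five~$T_i$. The relation $\sum T_i=0$ gives $T_i^4=-\sum_{j\neq i}T_i^3T_j$ and $T_i^3T_j\equiv-T_i^2T_j^2\pmod I$. Hence $\dim(R/I)_4\leq10$. On the other hand, if $qq'\in I$ for some $q'\in R_2$ then $q'$ vanishes at all the $P_{ij}$, so that $q'=0$. The ten-dimensional space $qR_2$ therefore maps onto $(R/I)_4$.
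\end{proof}

\begin{thebibliography}{MSTV}
\small

\bibitem[AM]{AM} M.~Artin and D.~Mumford, Some elementary examples of unirational varieties which are not rational, \emph{Proc.\ London Math.\ Soc.} 25 (1972).

\bibitem[Be1]{Be1} A.~Beauville, Le groupe de monodromie des familles universelles d'hypersurfaces et d'intersections compl\`etes, in: \emph{Complex analysis and algebraic geometry}, Lecture Notes in Math.~1194, Springer 1986.

\bibitem[Be2]{Be2} A.~Beauville, Fano threefolds and K3 surfaces, in: \emph{The Fano Conference}, Torino 2004.

\bibitem[BV]{BV} J.~Berg and A.~V\'arilly-Alvarado, Odd order obstructions to the Hasse principle on general K3 surfaces, \emph{Math.\ Comp.} 89 (2020), arXiv:1808.00879.

\bibitem[Br]{Br} M.~Bright, Brauer groups of diagonal quartic surfaces, \emph{J.~Symbolic Comput.} 41 (2006).

\bibitem[CX]{CX} Y.~Cao and F.~Xu, Strong approximation with Brauer--Manin obstruction for toric varieties, \emph{Ann.\ Inst.\ Fourier} 68 (2018).

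\bibitem[CTS]{CTS} J.-L.~Colliot-Th\'el\`ene and J.-J.~Sansuc, La descente sur les vari\'et\'es rationnelles~II, \emph{Duke Math.~J.} 54 (1987).

\bibitem[Co]{Co} P.~Corn, The Brauer--Manin obstruction on del Pezzo surfaces of degree~2, \emph{Proc.\ London Math.\ Soc.} 95 (2007).

\bibitem[Ek]{Ek} T.~Ekedahl, An infinite version of the Chinese remainder theorem, \emph{Comment.\ Math.\ Univ.\ St.\ Paul.} 40 (1991).

\bibitem[EJ]{EJ} A.-S.~Elsenhans and J.~Jahnel, Cubic surfaces violating the Hasse principle are Zariski dense in the moduli scheme, \emph{Adv.\ Math.} 280 (2015), arXiv:1312.2572.

\bibitem[HV]{HV} B.~Hassett and A.~V\'arilly-Alvarado, Failure of the Hasse principle on general K3 surfaces, \emph{J.~Inst.\ Math.\ Jussieu} 12 (2013), arXiv:1110.1738.

\bibitem[HVV]{HVV} B.~Hassett, A.~V\'arilly-Alvarado, and P.~Varilly, Transcendental obstructions to weak approximation on general K3 surfaces, \emph{Adv.\ Math.} 228 (2011), arXiv:1005.1879.

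\bibitem[JS]{JS} J.~Jahnel and D.~Schindler, Del Pezzo surfaces of degree four violating the Hasse principle are Zariski dense in the moduli scheme, \emph{Ann.\ Inst.\ Fourier} 67 (2017), arXiv:1411.2397.

\bibitem[KT]{KT} A.~Kresch and Yu.~Tschinkel, On the arithmetic of del Pezzo surfaces of degree~2, \emph{Proc.\ London Math.\ Soc.} 89 (2004).

\bibitem[vL]{vL} R.~van Luijk, K3 surfaces with Picard number one and infinitely many rational points, \emph{Algebra Number Theory} 1 (2007).

\bibitem[MSTV]{MSTV} K.~McKinnie, J.~Sawon, S.~Tanimoto, and A.~V\'arilly-Alvarado, Brauer groups on K3 surfaces and arithmetic applications, in: \emph{Brauer groups and obstruction problems}, Progr.\ Math.~320, Birkh\"auser 2017, arXiv:1404.5460.

\bibitem[Sa]{Sa} T.~Santens, Diagonal quartic surfaces with a Brauer--Manin obstruction, \emph{Compos.\ Math.} 159 (2023), arXiv:2201.04573.

\bibitem[Se]{Se} J.-P.~Serre, \emph{Lectures on the Mordell--Weil theorem}, Vieweg 1989.

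\bibitem[SD]{SD} P.~Swinnerton-Dyer, Arithmetic of diagonal quartic surfaces~II, \emph{Proc.\ London Math.\ Soc.} 80 (2000).

\bibitem[Te]{Te} T.~Terasoma, Complete intersections with middle Picard number~1 defined over~$\bbQ$, \emph{Math.~Z.} 189 (1985).

\end{thebibliography}
\end{document}
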